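\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Qw}{\mathcal{Q}_\omega}

\begin{document}

\title{Stably finite C$^*$-algebras and the Cuntz semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every stably finite C$^*$-algebra is shown to embed into a C$^*$-algebra $\mathcal M$ of real rank zero and stable rank one. One can choose $\mathcal M$ so that the Cuntz semigroup classifies the unital *-homomorphisms into $\mathcal M$ from \emph{every} separable, unital C$^*$-algebra. We also prove Schafhauser's conjecture that a separable, stably finite $A$ admits a faithful morphism $\Cu(A) \rightarrow \Cu(\Qw)$.

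As an application, we characterize stable finiteness for full crossed products of arbitrary unital C$^*$-algebras by free groups, and for reduced crossed products of exact ones. Finally, we construct a stably finite C$^*$-algebra which embeds in no ultraproduct of finite AW$^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

A separable C$^*$-algebra is \emph{matricial field} (MF) when it embeds into $\Qw$, the norm ultrapower of the universal UHF-algebra. The algebra $\Qw$ has real rank zero, stable rank one, and a totally ordered $\K_0$-group. In particular, MF-algebras are stably finite, and Blackadar and Kirchberg asked in \cite{BK} whether the converse holds. It does not, by \cite{MIP}. More recently, Ozawa has shown that the hyperfinite $\mathrm{II}_1$-factor is not quasidiagonal \cite{Ozawa}, and OpenAI has produced a simple, unital, stably finite C$^*$-algebra without a trace \cite{OpenAI, BR}. One is left to ask how much of the structure of $\Qw$ is a consequence of stable finiteness.

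Building on \cite{RS}, Schafhauser proposed in \cite{Schafhauser} to construct embeddings $A \rightarrow \Qw$ in two steps: first find a morphism of Cuntz semigroups $\Cu(A) \rightarrow \Cu(\Qw)$, and then lift it by a classification theorem. He carried out the first step for traces, and conjectured that stable finiteness always yields a \emph{faithful} morphism, that is, one which kills no non-zero element. For the second step he used the Ciuperca--Elliott--Robert Theorem \cite{CE, Robert}, which requires $A$ to be a limit of certain one-dimensional subhomogeneous algebras.

We carry out both steps with no restriction on $A$. The codomain then has to be enlarged, but the three properties of $\Qw$ listed above can be kept.

\begin{theorem}\label{thm:Embedding}
For a separable, unital C$^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is stably finite;
\item there is a faithful, unital $\Cu$-morphism $\Cu(A) \rightarrow \Cu(\Qw)$;
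\item $A$ embeds unitally into a separable C$^*$-algebra of real rank zero and stable rank one.
\end{enumerate}
\end{theorem}

The implication from (1) to (2) is the conjecture of \cite{Schafhauser}; the non-unital case follows by adjoining a unit. The implication from (1) to (3) comes from our main result.

\begin{theorem}\label{thm:Classification}
Every unital, stably finite C$^*$-algebra embeds unitally into a C$^*$-algebra $\mathcal M$ with real rank zero, stable rank one, and totally ordered $\K_0$-group, such that the following hold for every separable, unital C$^*$-algebra $A$.
\begin{enumerate}
\item Each unital $\Cu$-morphism $\Cu(A) \rightarrow \Cu(\mathcal M)$ is induced by a unital *-homomorphism $A \rightarrow \mathcal M$.
\item Unital *-homomorphisms $\varphi, \psi : A \rightarrow \mathcal M$ with $\Cu(\varphi) = \Cu(\psi)$ are unitarily equivalent.
\end{enumerate}
\end{theorem}

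Nuclearity, exactness, and the Universal Coefficient Theorem (UCT) play no role here. Starting from $\Qw$, we obtain a single algebra $\mathcal M \supseteq \Qw$ in which all unital morphisms $\Cu(A) \rightarrow \Cu(\Qw)$ lift, uniquely up to unitary equivalence.

The motivation in \cite{Schafhauser} came from crossed products. Call an action $\alpha$ of a group $\Gamma$ on $A$ \emph{incompressible} if a relation
\[ y + \alpha_{s_1}(x_1) + \cdots + \alpha_{s_k}(x_k) \ll x_1 + \cdots + x_k \]
in $\Cu(A)$, with $s_j \in \Gamma$, forces $y = 0$.

\begin{theorem}\label{thm:CrossedProducts}
Let a free group $F$ (possibly $\mathbb Z$) act on a unital C$^*$-algebra $A$. The full crossed product $A \rtimes F$ is stably finite if, and only if, the action is incompressible. When $A$ is exact, the same is true of the reduced crossed product $A \rtimes_\lambda F$.
\end{theorem}

Criteria of this kind go back to Pimsner \cite{Pimsner} and Brown \cite{Brown}, for actions of $\mathbb Z$ on commutative algebras and on AF-algebras. Rainone and Schafhauser \cite{RS} treated free groups acting on AH-algebras of real rank zero; see also \cite{Rainone}. Those three theorems also produce matricial approximations, which cannot be expected in our generality. Exactness cannot be dropped from the second statement, even for trivial actions, since by \cite{OpenAI} there is a stably finite $A$ with $A \otimes \mathrm C^*_\lambda(\mathbb F_2)$ properly infinite.

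The closest predecessor of the embedding theorem is due to Blackadar and Handelman \cite{BH}. An algebra with a separating family of bounded 2-quasitraces embeds into a finite AW$^*$-algebra, and these have real rank zero and stable rank one. Many stably finite algebras, such as the unitized compact operators, have no such family. One might hope to reach them all by taking ultraproducts. Our last result rules this out, and shows that the Blackadar--Kirchberg question has a negative answer even if matrix algebras are replaced by arbitrary simple, unital, stably finite C$^*$-algebras.

\begin{theorem}\label{thm:Example}
There is a separable, unital C$^*$-algebra of real rank zero and stable rank one which embeds in no norm ultraproduct of unital C$^*$-algebras having separating families of bounded 2-quasitraces.
\end{theorem}

The proofs use dimension functions with values in non-archimedean ordered groups, which we call ranks. The main step is that two ranks which agree on a common subalgebra extend to the full amalgamated free product. Higman's linearization trick reduces Cuntz comparison in the free product to the invertibility of a sum $h_1 + h_2$, with one term from each factor. The Hahn--Banach Theorem then gives a self-adjoint matrix over the common subalgebra which accounts for this invertibility, and we count its positive and negative parts. The statement is modelled on the work of Bergman \cite{Bergman} and Schofield \cite{Schofield} on coproducts of rings over a semisimple subring.

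Section 2 introduces ranks, and Section 3 constructs faithful ones. Section 4 contains the amalgamation theorem and the proofs of Theorems \ref{thm:Embedding} and \ref{thm:Classification}. Theorems \ref{thm:CrossedProducts} and \ref{thm:Example} are proved in Sections 5 and 6.

\section{Preliminaries}

Apart from ideals, all C$^*$-algebras below are unital, as are all inclusions, *-homomorphisms, and representations.

\subsection{The Cuntz Semigroup}

We refer to \cite{CEI, APT} for the Cuntz semigroup and the compact containment relation $\ll$. A $\Cu$-morphism preserves $0$, $+$, $\leq$, $\ll$, and suprema of increasing sequences. We write $\langle a \rangle$ for the class of a positive element, $n$ for $n \langle 1_A \rangle$, and $\varphi(x)$ for $\Cu(\varphi)(x)$. Call $x \in \Cu(A)$ \emph{bounded} if $x \leq n$ for some integer $n$. If $x \ll y$, then $x$ is bounded. We use three standard facts.

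\begin{itemize}
\item[(C1)] If $x' \ll x \leq n$, there is $z$ with $x' + z \leq n \leq x + z$ \cite[Lemma 7.2]{RW}.
\item[(C2)] If $A$ is stably finite and $n + y \leq n$, then $y = 0$.
\item[(C3)] The functor $\Cu$ preserves arbitrary inductive limits \cite[Corollary 3.2.9]{APT}. The ideals of $\Cu(A)$ are the $\Cu(I)$ for ideals $I$ of $A$, and $\Cu(A/I) = \Cu(A)/\Cu(I)$ \cite{CRS}.
\end{itemize}

To see (C2), let $a$ be a positive matrix with $\langle a \rangle \leq y$ and let $0 < \varepsilon < 1$. Then $(1-\varepsilon) 1_n \oplus (a - \varepsilon)_+ = r^*r$ for a matrix $r = (r_1 \ r_2)$ with $n$ rows. The square matrix $r_1$ is left invertible, hence invertible, and $r_1^* r_2 = 0$. So $r_2 = 0$, and it follows that $a = 0$.

\subsection{Ranks}

A \emph{scale} is a totally ordered rational vector space $G$ with a distinguished order unit $1 > 0$. Let $\Cu_G$ be the collection of subsets of $G_+$ of the form $\bigcup_{n \geq 1} [0, g_n]$, with $g_n \in G_+$, ordered by inclusion and added elementwise. We identify $g \in G_+$ with $[0, g]$. Then $\Cu_G$ is a Cuntz semigroup whose compact elements form $G_+$, and
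\[ \xi \ll \eta \iff \xi \leq g \leq \eta \text{ for some } g \in G_+. \]
Compact elements cancel: $g + \xi \leq g + \eta$ implies $\xi \leq \eta$. A unital inclusion of scales $G \subseteq H$ induces a $\Cu$-morphism $\Cu_G \rightarrow \Cu_H$ which reflects $\leq$ and $\ll$, and we regard it as an inclusion.

If $B$ has real rank zero and stable rank one and $\K_0(B)$ is a scale, then $\Cu(B) = \Cu_{\K_0(B)}$ (see \cite[Section 5.5]{APT}). This applies to $\Qw$, whose $\K_0$-group consists of the bounded rational sequences, compared along $\omega$.

\begin{definition}
A \emph{rank} on $A$ is a $\Cu$-morphism $\sigma : \Cu(A) \rightarrow \Cu_G$ with $\sigma(1) = 1$, where $G$ is a scale. It is \emph{faithful} if $\sigma(x) = 0$ implies $x = 0$, and in that case $(A, G, \sigma)$ is a \emph{ranked algebra}. An \emph{extension} of it is a ranked algebra $(A', G', \sigma')$ such that $A \subseteq A'$, $G \subseteq G'$, and $\sigma'$ induces $\sigma$ on $\Cu(A)$.
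\end{definition}

By (C3), every rank descends to a faithful rank on a quotient of $A$. Also by (C3), the inductive limit of a chain of extensions is an extension of each term. The limit rank is faithful because a non-zero ideal of the limit meets some term.

We give $\M_n(A)$ the rank $\sigma/n$, using $\Cu(\M_n(A)) = \Cu(A)$. Its extensions are the algebras $\M_n(A')$ for extensions $A'$ of $A$. If $A$ is separable, then $\Cu(A)$ is countably based, so any rank on $A$ takes values in $\Cu_{G_0}$ for a countable scale $G_0 \subseteq G$.

Ranks will be constructed by linear algebra. Let $L(A)$ be the rational vector space with a basis of symbols $[x]$, one for each bounded $x \in \Cu(A)$. Let $L^+(A)$ consist of the positive rational multiples of the elements
\[ \sum_j [y_j] - \sum_i [x_i], \qquad \text{where } \sum_i x_i \ll \sum_j y_j. \]
The sums are finite and may be empty. Clearing denominators shows that $L^+(A)$ is a convex cone.

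\begin{lemma}\label{lem:Regularize}
Let $G$ be a totally ordered rational vector space, and let $\rho : L(A) \rightarrow G$ be linear, with $\rho \geq 0$ on $L^+(A)$ and $\rho[1] > 0$. Then $0 \leq \rho[x] \leq n \rho[1]$ whenever $x \leq n$. Moreover,
\[ \sigma_\rho(x) = \sup_{x' \ll x} \rho[x'] \]
defines a rank, whose scale is the order ideal of $G$ with order unit $\rho[1]$. If $x' \ll x$, then $\sigma_\rho(x') \leq \rho[x'] \leq \sigma_\rho(x)$.
\end{lemma}

\begin{proof}
The first assertion holds because $0$ and $n$ are compact. Similarly, $\rho[0] = 0$. The supremum defining $\sigma_\rho(x)$ can be computed along any rapidly increasing sequence $(x_n)$ with supremum $x$, so it lies in $\Cu_G$. If $(y_n)$ is such a sequence for $y$, then
\[ \rho[x_n] + \rho[y_n] \leq \rho[x_{n+1} + y_{n+1}] \leq \rho[x_{n+2}] + \rho[y_{n+2}], \]
so $\sigma_\rho$ is additive. It is clearly unital and monotone. It preserves suprema, since $x' \ll \sup z_n$ implies $x' \ll z_n$ for some $n$. The last assertion is immediate, and it shows that $\sigma_\rho$ preserves $\ll$.
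\end{proof}

\begin{lemma}\label{lem:TotalOrder}
If $C$ is a convex cone in a rational vector space $V$, there is a total vector space order on $V/(C \cap -C)$ in which the image of $C$ is non-negative.
\end{lemma}

\begin{proof}
By Zorn's Lemma, the image of $C$ lies in a maximal cone $P$ with $P \cap -P = 0$. If $v \notin -P$, then $P + \mathbb Q_+ v$ is another such cone, so $v \in P$.
\end{proof}

\section{Faithful Morphisms on Cuntz Semigroups}

The following is an argument in the style of Tarski's theorem on invariant measures. Allowing infinitesimal values makes it possible to treat all elements at once.

\begin{lemma}\label{lem:Tarski}
Let $\approx$ be an equivalence relation on the bounded elements of $\Cu(A)$. There is a linear map $\rho$ from $L(A)$ to a totally ordered rational vector space such that
\begin{enumerate}
\item $\rho \geq 0$ on $L^+(A)$, and $\rho[x] = \rho[x']$ whenever $x \approx x'$;
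\item if $\rho[y] = 0$, then $y' + \sum_j x_j' \ll \sum_j x_j$ for some $y' \approx y$ and $x_j' \approx x_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the quotient of $L(A)$ with a basis indexed by the equivalence classes. Apply Lemma \ref{lem:TotalOrder} to the image $C$ of $L^+(A)$, and let $\rho$ be the quotient map. If $\rho[y] = 0$, then $-[y] \in C$. Hence there are an integer $m \geq 1$ and a relation $\sum_i z_i \ll \sum_j x_j$ with
\[ \sum_i [z_i] = m [y] + \sum_j [x_j] \quad \text{in } V. \]
The same basis vectors occur on both sides, with the same multiplicities. So the list $(z_i)$ consists of one element $x_j' \approx x_j$ for each $j$, together with $m$ elements equivalent to $y$.
\end{proof}

Suppose $\varphi, \psi : D \rightarrow A$ satisfy $\varphi(x) \approx \psi(x)$ for all bounded $x$, and that $\rho[1] > 0$. For $x' \ll x$ in $\Cu(D)$, Lemma \ref{lem:Regularize} gives
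\[ \sigma_\rho(\varphi(x')) \leq \rho[\varphi(x')] = \rho[\psi(x')] \leq \sigma_\rho(\psi(x)). \]
Taking suprema and using symmetry, we obtain
\begin{equation}\label{eq:Invariance}
\sigma_\rho \circ \varphi = \sigma_\rho \circ \psi.
\end{equation}

\begin{theorem}\label{thm:FaithfulRank}
An action of a group on $A \neq 0$ is incompressible if, and only if, $A$ has an invariant, faithful rank. In particular, $A$ is stably finite if, and only if, it has a faithful rank. If $A$ is separable, these ranks can be taken to have values in $\Cu(\Qw)$.
\end{theorem}

\begin{proof}
Suppose the action is incompressible, and apply Lemma \ref{lem:Tarski} to the orbit relation. Then $\rho[y] > 0$ for all bounded $y \neq 0$. So $\sigma_\rho$ is faithful, and it is invariant by \eqref{eq:Invariance}. Conversely, let $\sigma$ be invariant and faithful, and suppose $y + \sum \alpha_{s_j}(x_j) \ll \sum x_j$. With $\xi = \sigma(\sum x_j)$, there is $g \in G_+$ such that $\sigma(y) + \xi \leq g \leq \xi$. Hence $\sigma(y) + g \leq g$, and $y = 0$.

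For the second statement, we show that $A$ is stably finite exactly when $y + x \ll x$ forces $y = 0$. A proper isometry in $\M_n(A)$ gives such a relation with $x = n$ and $y \neq 0$. Now let $A$ be stably finite and $y + x \ll x$. Choose $x' \ll x'' \ll x$ with $y + x \leq x'$. By (C1), there are $n$ and $z$ with $x' + z \leq n \leq x'' + z$. Then
\[ y + n \leq y + x + z \leq x' + z \leq n, \]
and $y = 0$ by (C2).

For the last statement, it suffices to embed a countable scale $G$ into $\K_0(\Qw)$. Enumerate its strictly positive elements as $g_1 = 1, g_2, \ldots$. No non-trivial combination of $g_1, \ldots, g_k$ with non-negative coefficients vanishes. By Farkas's Lemma, there is a linear map $f_k : G \rightarrow \mathbb Q$ which is strictly positive on these elements and has $f_k(1) = 1$. If $-n < g < n$, then $|f_k(g)| < n$ for all large $k$. So $g \mapsto (f_k(g))_k$ is a unital order embedding into $\K_0(\Qw)$.
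\end{proof}

\section{Amalgamation and Classification}

\subsection{Amalgamating Ranks}

For an infinite cardinal $\kappa$, let $\Pi_A$ be the sum of $\kappa$ copies of the universal representation of $A$. We always take $\kappa$ larger than the dimensions of the finitely many representations, universal or otherwise, under discussion. If $D \subseteq A$ and $\pi$ is a representation of $D$, then
\begin{equation}\label{eq:Absorb}
\pi \oplus \Pi_A|_D \cong \Pi_A|_D \cong \Pi_D.
\end{equation}
Indeed, states on $D$ extend to $A$. So each of the three is a sum of $\kappa$ cyclic representations in which every cyclic representation of $D$ occurs $\kappa$ times.

In this subsection, $D$ is a common subalgebra of $A_1$ and $A_2$, and $P = A_1 *_D A_2$ is the full amalgamated free product. We write $h > 0$ if $h$ is positive and invertible. The next lemma is dual to the known fact that states which agree on $D$ have a common extension to $P$ (see \cite{DK}).

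\begin{lemma}\label{lem:Separation}
If $h_i \in \M_N(A_i)$ are self-adjoint and $h_1 + h_2 > 0$ in $\M_N(P)$, there is a self-adjoint $d \in \M_N(D)$ with $h_1 - d > 0$ and $h_2 + d > 0$.
\end{lemma}

\begin{proof}
Since $\M_N(P) = \M_N(A_1) *_{\M_N(D)} \M_N(A_2)$, we may assume $N = 1$. If no $d$ exists, the affine space of pairs $(h_1 - d, h_2 + d)$ misses the open cone of positive invertible elements in $(A_1 \oplus A_2)_{\mathrm{sa}}$. The Hahn--Banach Theorem gives positive functionals $f_i$ on $A_i$, not both zero, with
\[ f_1(h_1 - d) + f_2(h_2 + d) \leq 0 \quad \text{for all } d \in D_{\mathrm{sa}}. \]
Thus $f_1$ and $f_2$ agree on $D$, and we may assume they are states.

Let $(\pi_i, H_i, \xi_i)$ be their GNS-triples. The subspaces $\overline{\pi_i(D) \xi_i}$ carry the same cyclic representation of $D$. Applying \eqref{eq:Absorb} to their complements, we find a unitary which intertwines the restrictions to $D$ of $\pi_1 \oplus \Pi_{A_1}$ and $\pi_2 \oplus \Pi_{A_2}$ and sends $\xi_1$ to $\xi_2$. This yields a representation of $P$ with a vector state extending both $f_i$. That state is non-positive on $h_1 + h_2$, a contradiction.
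\end{proof}

Now let $\sigma_i : \Cu(A_i) \rightarrow \Cu_G$ be ranks which induce the same rank on $D$. For $t = (t_1, t_2) \in \Cu(A_1) \oplus \Cu(A_2)$, let $\iota(t) \in \Cu(P)$ be the sum of the images of $t_1$ and $t_2$, and put $\sigma_0(t) = \sigma_1(t_1) + \sigma_2(t_2)$. Both $\iota$ and $\sigma_0$ are $\Cu$-morphisms.

\begin{lemma}\label{lem:Key}
If $\iota(t) \leq \iota(s)$, then $\sigma_0(t) \leq \sigma_0(s)$.
\end{lemma}

\begin{proof}
We first show that for an integer $n \geq 1$,
\begin{equation}\label{eq:Special}
n \leq \iota(s) \implies n \leq \sigma_0(s).
\end{equation}
As $n$ is compact, we may assume $s_i = \langle c_i \rangle$ for positive matrices $c_i$ over $A_i$. Put $c = c_1 \oplus c_2$. There is a matrix $Z$ over $P$, with $n$ columns, such that $Z^* c Z > 0$. After a perturbation, its entries lie in the algebra generated by $A_1$ and $A_2$. Then
\[ Z = Z_k \cdots Z_1, \]
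where each $Z_j$ is an $n_j \times n_{j-1}$ matrix over $A_1$ or over $A_2$, and $n_0 = n$. Indeed, the set of such products contains the matrices whose only non-zero entry is a word. It is closed under direct sums, as $X \oplus Y = (X \oplus 1)(1 \oplus Y)$, and hence under sums.

Let $N = n_0 + \cdots + n_k$, and let $r_j \in \M_{n_j, N}(\mathbb C)$ select the $j$th block of coordinates. Define
\[ h = r_k^* (c_1 \oplus 0) r_k + r_k^* (0 \oplus c_2) r_k + \sum_{j=1}^k (r_j - Z_j r_{j-1})^* (r_j - Z_j r_{j-1}). \]
Suppose $h \xi = 0$ in some representation of $P$, where $\xi = (\xi_0, \ldots, \xi_k)$. Then $\xi_j = Z_j \xi_{j-1}$ and $c \xi_k = 0$. So $cZ\xi_0 = 0$, whence $\xi_0 = 0$ and $\xi = 0$. Thus no state vanishes on $h$, and $h > 0$.

Each summand of $h$ is a positive matrix over one of the $A_i$. Collecting them gives $h = h_1 + h_2$ with $h_i \in \M_N(A_i)_+$. The $j$th term of the last sum has Cuntz class at most $n_j$, so
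\[ \sigma_1 \langle h_1 \rangle + \sigma_2 \langle h_2 \rangle \leq \sigma_0(s) + (N - n). \]
Take $d$ from Lemma \ref{lem:Separation}. Then $h_1 + d_- > 0$ and $h_2 + d_+ > 0$, while $\langle d_- \rangle + \langle d_+ \rangle \leq N$ in $\Cu(D)$. Since the ranks agree on $D$,
\[ 2N \leq \sigma_1 \langle h_1 \rangle + \sigma_1 \langle d_- \rangle + \sigma_2 \langle h_2 \rangle + \sigma_2 \langle d_+ \rangle \leq \sigma_0(s) + (2N - n). \]
Cancelling $2N - n$ proves \eqref{eq:Special}.

Now assume $\iota(t) \leq \iota(s)$, and let $g \in G_+$ satisfy $g \leq \sigma_0(t)$. Choose $t'' \ll t' \ll t$ with $g \leq \sigma_0(t'')$. By (C1) in each coordinate, there are $z$ and positive integers $m_1, m_2$ with $t'' + z \leq (m_1, m_2) \leq t' + z$. For $n = m_1 + m_2$ we have $n \leq \iota(s + z)$. By \eqref{eq:Special}, $n \leq \sigma_0(s) + g'$ for some $g' \in G_+$ with $g' \leq \sigma_0(z)$. Therefore
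\[ g + g' \leq \sigma_0(t'' + z) \leq n \leq \sigma_0(s) + g', \]
and $g \leq \sigma_0(s)$.
\end{proof}

\begin{theorem}\label{thm:Amalgamation}
There are a scale $H \supseteq G$ and a rank $\Cu(A_1 *_D A_2) \rightarrow \Cu_H$ which induces $\sigma_i$ on $A_i$ for $i = 1, 2$.
\end{theorem}

\begin{proof}
Let $C$ be the convex cone in $G \oplus L(P)$ generated by $G_+$, by $L^+(P)$, and by the elements
\[ [\iota(t)] - g \quad (g \leq \sigma_0(t)) \qquad \text{and} \qquad g - [\iota(t)] \quad (\sigma_0(t) \leq g), \]
where $g \in G_+$ and $t$ has bounded coordinates. We claim $C \cap G = G_+$. After multiplication by a positive integer, an element of $C$ has the form
\[ g_0 + \sum_j [y_j] - \sum_i [x_i] + \sum_k \big([\iota(t^k)] - g_k\big) + \sum_l \big(g_l' - [\iota(s^l)]\big), \]
where $g_0 \geq 0$ and $x = \sum x_i \ll y = \sum y_j$. Put $t = \sum t^k$ and $s = \sum s^l$. If the element lies in $G$, the symbols cancel in pairs, so $y + \iota(t) = x + \iota(s)$ in $\Cu(P)$. By (C1), there are $n$ and $z$ with $x + z \leq n \leq y + z$. Hence
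\[ n + \iota(t) \leq y + z + \iota(t) = x + z + \iota(s) \leq n + \iota(s). \]
Since $n = \iota(n, 0)$, Lemma \ref{lem:Key} gives
\[ n + \sum g_k \leq n + \sigma_0(t) \leq n + \sigma_0(s) \leq n + \sum g_l'. \]
So $g_0 - \sum g_k + \sum g_l' \geq 0$, as claimed.

Let $\rho : G \oplus L(P) \rightarrow H$ be the totally ordered quotient given by Lemma \ref{lem:TotalOrder}. By the claim, $\rho$ is an order embedding on $G$. Taking $t = (1, 0)$ shows $\rho[1] = 1$. So $H$ is a scale containing $G$, and Lemma \ref{lem:Regularize} gives a rank $\sigma_\rho$ on $P$. For $t'' \ll t' \ll t$, choose $g, g' \in G_+$ with $\sigma_0(t'') \leq g \leq \sigma_0(t') \leq g' \leq \sigma_0(t)$. Then $g \leq \rho[\iota(t')] \leq g'$, and so
\[ \sigma_0(t'') \leq \sigma_\rho(\iota(t)) \quad \text{and} \quad \sigma_\rho(\iota(t')) \leq \sigma_0(t). \]
Taking suprema gives $\sigma_\rho \circ \iota = \sigma_0$.
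\end{proof}

Suppose $\sigma_1$ and $\sigma_2$ are faithful, and pass to the quotient of $P$ on which the new rank is faithful. The $A_i$ still embed in this quotient. We obtain a common extension of $A_1$ and $A_2$ in which the two copies of $D$ are identified.

\begin{corollary}\label{cor:OneStep}
Let $(B, G, \sigma)$ be a ranked algebra, and let $A$ be a C$^*$-algebra.
\begin{enumerate}
\item For each rank $\theta : \Cu(A) \rightarrow \Cu_G$, there are an extension $(B', G', \sigma')$ and a *-homomorphism $\varphi : A \rightarrow B'$ with $\sigma' \circ \varphi = \theta$.
\item If $\varphi, \psi : A \rightarrow \M_n(B)$ satisfy $\sigma \circ \varphi = \sigma \circ \psi$, then they are unitarily equivalent in $\M_n(B')$ for some extension $B'$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), pass to the quotient of $A$ on which $\theta$ is faithful, and amalgamate it with $B$ over $\mathbb C$.

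For (2), we use the description of an HNN extension as a corner of an amalgamated free product (cf.\ \cite{Ueda}). We may assume $n = 1$. As $\sigma$ is faithful, $\varphi$ and $\psi$ have the same kernel, so we may assume both are injective. Embed $A \oplus A$ into $\M_2(B)$ by $\varphi \oplus \psi$, and into $\M_2(A)$ as the diagonal. The faithful ranks $\sigma/2$ and $(\sigma \circ \varphi)/2$ agree on $A \oplus A$. Amalgamating gives an extension $\M_2(B')$ of $\M_2(B)$ which contains $\M_2(A)$. The matrix unit $e_{21}$ of $\M_2(A)$ has the form $\left(\begin{smallmatrix} 0 & 0 \\ u & 0 \end{smallmatrix}\right)$ for a unitary $u \in B'$. The identity $e_{21} (a \oplus 0) e_{21}^* = 0 \oplus a$ says that $u \varphi(a) u^* = \psi(a)$.
\end{proof}

\subsection{The Classification Theorem}

\begin{theorem}\label{thm:Universal}
Every ranked algebra has an extension $(\mathcal M, G, \sigma)$ such that, for all separable $A$,
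\begin{itemize}
\item[(E)] every rank $\Cu(A) \rightarrow \Cu_G$ equals $\sigma \circ \varphi$ for some $\varphi : A \rightarrow \mathcal M$;
\item[(U)] if $\varphi, \psi : A \rightarrow \M_n(\mathcal M)$ and $\sigma \circ \varphi = \sigma \circ \psi$, then $\varphi$ and $\psi$ are unitarily equivalent.
\end{itemize}
The algebra $\mathcal M$ has real rank zero and stable rank one, $\K_0(\mathcal M) = G$, and $\sigma$ is an isomorphism.
\end{theorem}

\begin{proof}
We build a chain of extensions $(B_\lambda, G_\lambda, \sigma_\lambda)$, indexed by the countable ordinals. Start with the given algebra, and take inductive limits at limit ordinals. Up to isomorphism, the problems in Corollary \ref{cor:OneStep} with $B = B_\lambda$ and $A$ separable form a set. Well-order this set and solve the problems one after another, again taking inductive limits, to obtain $B_{\lambda + 1}$.

Let $(\mathcal M, G, \sigma)$ be the limit of the chain. Every countable subset of $\mathcal M$ lies in some $B_\lambda$, and every countable subset of $G$ lies in some $G_\lambda$. So each instance of (E) or (U) is defined at some stage and solved at the next.

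Let $a \in \mathcal M$ be a positive contraction, and let $\varphi : C[0, 1] \rightarrow \mathcal M$ be its functional calculus. The rank $\sigma \circ \varphi$ takes values in $\Cu_H$ for a countable scale $H \subseteq G$. By \cite{EHS}, there is a unital AF-algebra $E$ with $\K_0(E) = H$, and then $\Cu(E) = \Cu_H$. Unital $\Cu$-morphisms from $C[0,1]$ to algebras of stable rank one are induced by *-homomorphisms \cite{CE, Robert}. So there is $\psi : C[0, 1] \rightarrow E$ with $\Cu(\psi) = \sigma \circ \varphi$. By (E), there is $\theta : E \rightarrow \mathcal M$ such that $\sigma \circ \theta$ is the inclusion $\Cu_H \subseteq \Cu_G$. By (U), $\varphi$ is unitarily equivalent to $\theta \circ \psi$. Thus $a$ lies in an AF-subalgebra, and $\mathcal M$ has real rank zero.

Now take $A = \mathbb C^2$. By (E), each $g \in G$ with $0 \leq g \leq 1$ is the rank of a projection. By (U), projections in $\M_n(\mathcal M)$ of equal rank are unitarily equivalent. So $\sigma$ identifies the Murray--von Neumann semigroup of $\mathcal M$ with $G_+$. In particular, $\mathcal M$ has cancellation, which together with real rank zero gives stable rank one \cite[Proposition 6.5.2]{Kbook}. It follows that $\K_0(\mathcal M) = G$ and that $\sigma$ is an isomorphism.
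\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Classification}]
Choose a faithful rank by Theorem \ref{thm:FaithfulRank}, and apply Theorem \ref{thm:Universal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Embedding}]
Theorem \ref{thm:FaithfulRank} gives the equivalence of (1) and (2). If (1) holds, embed $A$ into $\mathcal M$ by Theorem \ref{thm:Classification}. Every separable subalgebra of $\mathcal M$ lies in a separable subalgebra of real rank zero and stable rank one \cite[Section II.8.5]{Encyclopedia}, so (3) holds. Finally, stable rank one implies stable finiteness.
\end{proof}

\section{Applications to Crossed Products}

We prove Theorem \ref{thm:CrossedProducts}. Let $\alpha$ be the action and let $S$ be a free basis of $F$. If either crossed product is stably finite, a faithful rank on it induces an invariant, faithful rank on $A$. So the action is incompressible by Theorem \ref{thm:FaithfulRank}. For the converse statements, that theorem provides an invariant, faithful rank $\sigma : \Cu(A) \rightarrow \Cu_G$, which we fix.

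\subsection{The Full Crossed Product}

Apply Corollary \ref{cor:OneStep}(2) to the pairs $(\mathrm{id}_A, \alpha_s)$, $s \in S$, one after another. This gives a ranked, hence stably finite, algebra $B \supseteq A$ and a *-homomorphism $\pi : A \rtimes F \rightarrow B$ which is the identity on $A$. It suffices to show that $\pi$ kills no non-zero projection in $\M_n(A \rtimes F)$, for $\pi$ kills the defect projection of any isometry. We use a homotopy; compare Shulman's homotopy arguments for the MF property in \cite{Shulman}.

Consider the representations $\Pi_0 = \Pi_{A \rtimes F}$ and $\Pi_1 = \Pi_B \circ \pi$. By \eqref{eq:Absorb}, we may assume they agree on $A$. Let $u_s$ be the canonical unitaries. Then $\Pi_0(u_s)^* \Pi_1(u_s)$ lies in the von Neumann algebra $\Pi_0(A)'$, so it equals $e^{ih_s}$ for a self-adjoint $h_s \in \Pi_0(A)'$. The formulas
\[ \Pi_t|_A = \Pi_0|_A, \qquad \Pi_t(u_s) = \Pi_0(u_s) e^{ith_s} \quad (s \in S) \]
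define a point-norm continuous path of representations. For a projection $p$, the norm of $\Pi_t(p)$ is therefore constant. Since $\Pi_0$ is faithful, $\pi(p) = 0$ implies $p = 0$. \qed

\subsection{The Reduced Crossed Product}

Let $A$ be exact, and suppose $A \rtimes_\lambda F$ is not stably finite. After replacing $A$ by a matrix algebra over $A$, there is an isometry $v \in A \rtimes_\lambda F$ with $q = 1 - vv^* \neq 0$. We will construct a real-valued index which is non-zero on $v$, and then show that it vanishes identically.

\emph{Step 1: the index.} Let $a_0 = \mathbb E(q) \neq 0$, where $\mathbb E$ is the canonical expectation. For $\varepsilon \geq 0$, let $J_\varepsilon$ be the invariant ideal of $A$ generated by $(a_0 - \varepsilon)_+$. The image of $q$ in $(A/J_0) \rtimes_\lambda F$ has zero expectation, so it vanishes. As $F$ is exact, $q \in J_0 \rtimes_\lambda F$. Being a projection, $q$ lies in $J \rtimes_\lambda F$ with $J = J_\varepsilon$ for some $\varepsilon > 0$. In particular, $a_0 \in J$.

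Choose $g \in G_+$ with $\sigma \langle (a_0 - \varepsilon)_+ \rangle \leq g \leq \sigma \langle a_0 \rangle$. Then $g > 0$, since $J \neq 0$. Because $G$ is totally ordered,
\[ \mu(x) = \sup \{ r \in \mathbb Q_+ : r g \leq \sigma(x) \} \in [0, \infty] \]
is additive on $\Cu(A)$. It also preserves zero, order, and suprema, and it is invariant. By \cite[Section 4]{ERS}, $\mu$ is the dimension function of a lower semicontinuous 2-quasitrace $\tau$. As $A$ is exact, $\tau$ is additive (\cite{Haagerup}; see \cite[Remark 2.29(i)]{BlanchardKirchberg} for the unbounded case). The inequality $\mu \langle (a_0 - \varepsilon)_+ \rangle \leq 1$ shows that $\tau$ is densely finite on $J$. The inequality $\mu \langle a_0 \rangle \geq 1$ shows that $\tau(a_0) > 0$.

Let $\pi$ be the GNS-representation of $\tau|_J$, extended to $A$, and let $N = \pi(J)''$. The action extends to $N$, and $\tau$ induces an invariant, faithful, normal, semifinite trace on $N$. We also write $\tau$ for the dual trace $\tau \circ \mathbb E$ on the von Neumann algebra $N \rtimes F$. Let $\mathcal I \subseteq N \rtimes F$ be the norm closed ideal generated by the projections of finite trace. Then $\pi$ extends to $A \rtimes_\lambda F$ and maps $J \rtimes_\lambda F$ into $\mathcal I$. With $\bar A = A/J$, exactness of $F$ gives a homomorphism
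\[ \mathrm{ind} : \K_1(\bar A \rtimes_\lambda F) \longrightarrow \K_1((N \rtimes F)/\mathcal I) \longrightarrow \K_0(\mathcal I) \overset{\tau}{\longrightarrow} \mathbb R. \]
If a unitary lifts to a partial isometry $T$ over $N \rtimes F$, its index is $\tau(1 - T^*T) - \tau(1 - TT^*)$. The image of $v$ therefore has index $-\tau(a_0) \neq 0$.

\emph{Step 2: generators of $\K_1$.} Consider finitely many projections $p_j$ in matrix algebras over $\bar A$ and elements $s_j \in S \cup \{1\}$. Put $p = \bigoplus p_j$, and let $U = \bigoplus \lambda_{s_j} 1$ have blocks of the same sizes. If $w$ is a matrix over $\bar A$ with $w^*w = p$ and $ww^* = UpU^*$, then
\begin{equation}\label{eq:Unitary}
U^* w + 1 - p
\end{equation}
is a unitary over $\bar A \rtimes_\lambda F$. We claim these unitaries generate $\K_1(\bar A \rtimes_\lambda F)$.

By continuity, we may assume here that $S$ is finite. Pimsner and Voiculescu \cite[Theorem 3.5]{PV} give an exact sequence
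\[ \K_1(\bar A) \longrightarrow \K_1(\bar A \rtimes_\lambda F) \overset{\partial}{\longrightarrow} \bigoplus_{s \in S} \K_0(\bar A) \xrightarrow{\ \sum (1 - \alpha_s^{-1})\ } \K_0(\bar A). \]
The $s$th component of $\partial$ is the index map of the Toeplitz extension in which $\lambda_s$ lifts to an isometry and the other generators lift to unitaries. So, up to an overall sign, it sends \eqref{eq:Unitary} to $\sum_{s_j = s} [\alpha_s(p_j)]$.

An element in the kernel of the last map can be written as $([\alpha_s(p_s)] - m[1])_s$, where $\sum [p_s] = \sum [\alpha_s(p_s)]$. After adding an identity block with $s_j = 1$, a partial isometry $w$ as above exists. Both $\lambda_s^*$ and the unitaries over $\bar A$ are also of the form \eqref{eq:Unitary}. The claim now follows from exactness of the sequence.

\emph{Step 3: the unitaries \eqref{eq:Unitary} have index zero.} Using functional calculus, choose positive contractive lifts $a_j$ and $a_j'$ of $p_j$ with $a_j a_j' = a_j'$. Put
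\[ a = \bigoplus a_j, \qquad a' = \bigoplus a_j', \qquad b = UaU^*, \qquad b' = Ua'U^*. \]
These are matrices over $A$. Let $w_0$ be a contractive lift of $w$, and put $z = b' w_0 a'$. Then $z$ lifts $w$, and $za = z = bz$. Define
\[ c = a + z^*z \qquad \text{and} \qquad d = b + zz^*. \]
As $a$ acts as a unit on $z^*z$, we have $a = \min(c, 1)$ and $z^*z = (c - 1)_+$. Likewise $b = \min(d, 1)$ and $zz^* = (d - 1)_+$. Modulo $J$, the spectra of $c$ and $d$ lie in $\{0, 2\}$.

For $0 < r < t \leq \infty$, let $c(r, t) \in \Cu(A)$ be the class of $h(c)$, where $h \geq 0$ is continuous with open support $(r, t)$. Define $d(r, t)$ similarly. The invariance of $\sigma$ and the equivalence of $z^*z$ with $zz^*$ give
\begin{equation}\label{eq:Tails}
\sigma(c(\tfrac12, \infty)) = \sigma(d(\tfrac12, \infty)) \qquad \text{and} \qquad c(t, \infty) = d(t, \infty) \quad (t \geq 1).
\end{equation}
Let $\frac32 < t < t' < t'' < 2$, and choose $k \in G_+$ with $\sigma(c(t', \infty)) \leq k \leq \sigma(c(t, \infty))$. By \eqref{eq:Tails},
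\[ k + \sigma(c(\tfrac12, t)) \leq \sigma(c(\tfrac12, \infty)) = \sigma(d(\tfrac12, \infty)) \leq k + \sigma(d(\tfrac12, t'')). \]
Cancelling $k$ gives $\mu(c(\frac12, t)) \leq \mu(d(\frac12, t''))$.

Let $e$ and $e'$ be the spectral projections of $\pi(c)$ for $(\frac12, 2]$ and $(\frac32, 2]$. Let $f$ and $f'$ be the corresponding projections of $\pi(d)$. The numbers $\mu(c(\frac12, t))$ and $\mu(d(\frac12, t''))$ are the traces of the spectral projections for these open intervals. They are finite, since the intervals have compact closure in $(0, 2)$ and $\tau$ is densely finite on $J$. Letting $t''$ decrease to $\frac32$, we get $\tau(e - e') \leq \tau(f - f')$. Equality holds by symmetry.

Now $e = \chi_{(1/2, 1]}(\pi(a))$, so $f = UeU^*$. The polar decomposition of $\pi(z) e'$ gives a partial isometry $z_0$ from $e'$ to $f'$. Since $a$ and $z^*z$ are projections modulo $J$, we have $e \equiv \pi(a)$ and $z_0 \equiv \pi(z)$ modulo $\mathcal I$. So $T = U^* z_0 + 1 - e$ is a partial isometry lifting \eqref{eq:Unitary}, and
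\[ \tau(1 - T^*T) - \tau(1 - TT^*) = \tau(e - e') - \tau(f - f') = 0. \]
By Step 2, $\mathrm{ind} = 0$. This contradicts Step 1 and completes the proof of Theorem \ref{thm:CrossedProducts}. \qed

\medskip

In real rank zero, we recover the criterion of \cite{Brown, RS} without the AF or AH hypothesis.

\begin{corollary}
Let a free group $F$ act on an exact, stably finite C$^*$-algebra $A$ of real rank zero. Then $A \rtimes_\lambda F$ is stably finite if, and only if, the subgroup of $\K_0(A)$ generated by the elements $x - \alpha_s(x)$ meets $\K_0^+(A)$ only in $0$.
\end{corollary}

\begin{proof}
An invariant, faithful rank induces a homomorphism on $\K_0(A)$ which kills this subgroup and is strictly positive on non-zero projections. Conversely, suppose $y + \sum \alpha_{s_j}(x_j) \ll \sum x_j$ with $y \neq 0$. By real rank zero, we may shrink $y$ and the $x_j$ to classes of projections, keeping these conditions. Then $\sum (x_j - \alpha_{s_j}(x_j))$ is the class of a non-zero projection, and it is non-zero in $\K_0(A)$ by stable finiteness.
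\end{proof}

\section{An Algebra without Quasitracial Approximations}

We prove Theorem \ref{thm:Example}. As in \cite{Wassermann, Ozawa}, the obstruction comes from Kazhdan projections. Stable finiteness of the example is supplied by Theorem \ref{thm:Universal}.

Let $\Gamma$ be a countable dense subgroup of $K = \mathrm{SO}(5)$ which has property (T) as a discrete group \cite{Margulis}. We identify finite dimensional representations of $K$ with their characters. Define functions on $K$ by
\[ \zeta(k) = \tfrac15 \mathrm{Tr}(k) \qquad \text{and} \qquad \chi = \tfrac12 (1 + \zeta). \]
Then $0 \leq \chi \leq 1$ and $1 - \chi(k) = \|1 - k\|_{\mathrm{HS}}^2 / 20$. The functions $\gamma = 10$ and $\delta = 10 \chi$ are representations of dimension $10$. By the binomial theorem, $(\gamma - \delta)^{13} = \alpha - \beta$ for representations $\alpha$ and $\beta$ of a common dimension $d$. Let
\[ B = \M_d(\mathrm C^*(\Gamma)) \oplus \M_{10}, \]
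and let $e$ be a rank one projection in the second summand. With $u_s$ the canonical unitaries, define $\varphi, \psi : \mathrm C^*(\Gamma) \rightarrow B$ by
\[ \varphi(u_s) = (\alpha(s) \otimes u_s) \oplus \delta(s), \qquad \psi(u_s) = (\beta(s) \otimes u_s) \oplus \gamma(s). \]

\begin{lemma}\label{lem:ExampleRank}
There is a rank $\sigma$ on $B$ with $\sigma \circ \varphi = \sigma \circ \psi$ and $\sigma \langle e \rangle \neq 0$.
\end{lemma}

\begin{proof}
For bounded $x, x' \in \Cu(B)$, write $x \approx x'$ if
\[ x + \varphi(a) + \psi(b) = x' + \psi(a) + \varphi(b) \]
for some bounded $a, b \in \Cu(\mathrm C^*(\Gamma))$. This is an equivalence relation compatible with addition, and $\varphi(a) \approx \psi(a)$. Take $\rho$ from Lemma \ref{lem:Tarski}. By \eqref{eq:Invariance}, it suffices to show $\rho[\langle e \rangle] \neq 0$. Otherwise, there are bounded $x$, $a$, and $b$ with
\begin{equation}\label{eq:Compression}
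\langle e \rangle + x + \varphi(a) + \psi(b) \leq x + \psi(a) + \varphi(b).
\end{equation}

For a representation $\pi$ of $K$, put $r(\pi) = \operatorname{rank} \pi(a) - \operatorname{rank} \pi(b)$, and extend $r$ linearly to the span of the characters. Since $a$ and $b$ are bounded, the sequence $f(n) = r(\chi^n) = 10^{-n} r(\delta^{\otimes n})$ is bounded. Put $\nabla f(n) = f(n) - f(n+1)$.

Take ranks in \eqref{eq:Compression} under the representation $\mathrm{id} \otimes \delta^{\otimes n}$ of the first summand. This gives $r((\alpha - \beta) \chi^n) \leq 0$, that is, $\nabla^{13} f \leq 0$. The second summand gives $r(\gamma - \delta) \geq 1$, so $\nabla f(0) > 0$.

These conclusions are incompatible. If $k \geq 1$ and $\nabla^{k+1} f \leq 0$, then $\nabla^k f$ is increasing. It cannot take a positive value, since $\nabla^{k-1} f$ is bounded. By downward induction, $\nabla f \leq 0$.
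\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Example}]
Apply Theorem \ref{thm:Universal} to the quotient of $B$ on which the rank of Lemma \ref{lem:ExampleRank} is faithful. We obtain $\theta : B \rightarrow \mathcal M$ with $\theta(e) \neq 0$, and a unitary $w \in \mathcal M$ conjugating $\theta \circ \varphi$ to $\theta \circ \psi$. Let $A \subseteq \mathcal M$ be a separable subalgebra of real rank zero and stable rank one which contains $\theta(B)$ and $w$.

Suppose $A \subseteq \prod_{\mathcal U} C_i$, where each $C_i$ has a separating family of bounded 2-quasitraces. Passing to corners, we may assume the inclusion is unital. Fix a finite generating set $S \subseteq \Gamma$. For $\mathcal U$-almost all $i$, lift the restriction of $\theta$ to $\M_d \oplus \M_{10}$ to a unital *-homomorphism into $C_i$. Let $e_i$ be the image of $e$, and let $q_i$ be the image of a minimal projection of $\M_d$. Lift $w$ to unitaries $w_i$, and lift the images of the $u_s$, $s \in S$, to unitaries $u_{s,i} \in q_i C_i q_i$. Put
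\begin{align*}
\varphi_i(s) &= (\alpha(s) \otimes u_{s,i}) \oplus (\delta(s) \otimes e_i), \\
\psi_i(s) &= (\beta(s) \otimes u_{s,i}) \oplus (\gamma(s) \otimes e_i).
\end{align*}
Then $\| w_i \varphi_i(s) w_i^* - \psi_i(s) \| \rightarrow 0$ along $\mathcal U$.

For a tuple of unitaries $v = (v_s)_{s \in S}$, let $\Delta(v) = \sum_s (1 - v_s)^*(1 - v_s)$. By property (T), there is $\eta > 0$ such that the spectrum of $\Delta(v)$ misses $(0, 3\eta)$ whenever $v$ defines a representation of $\Gamma$. For almost all $i$, the spectrum of $\Delta(\pi(s) \otimes u_{s,i})$ misses $[\eta, 2\eta]$ for \emph{all} finite dimensional representations $\pi$ of $K$. Indeed, for any choice of $\pi_i$, the unitaries $(\pi_i(s) \otimes u_{s,i})_i$ define a representation of $\Gamma$ in an ultraproduct.

The operators $\Delta(\pi \otimes \varphi_i)$ and $\Delta(\pi \otimes \psi_i)$ therefore have the same gap. They are unitarily equivalent up to an error which tends to zero uniformly in $\pi$. So for almost all $i$, their spectral projections for $[0, \eta]$ are equivalent for every $\pi$. Fix such an $i$ with $e_i \neq 0$, and a normalized 2-quasitrace $\tau$ on $C_i$ with $\tau(e_i) > 0$.

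Extend $\tau$ additively to projections in matrix algebras. Let $m(\pi) \in [0, \dim \pi]$ be its value on the spectral projection of $\Delta(\pi(s) \otimes u_{s,i})$ for $[0, \eta]$. Then $m$ is additive, so it extends linearly to the span of the characters. Since $\Gamma$ is dense, the space of $\Gamma$-invariant vectors of $\pi$ has dimension $\int_K \pi$. The equivalence of the spectral projections gives
\[ m(\pi \alpha) + \tau(e_i) \int_K \pi \delta = m(\pi \beta) + \tau(e_i) \int_K \pi \gamma. \]
Taking $\pi = \delta^{\otimes n}$, we obtain
\begin{equation}\label{eq:Decay}
10^{12} \, m\big(\chi^n (1 - \chi)^{13}\big) = \tau(e_i) \int_K \chi^n (1 - \chi).
\end{equation}

As a polynomial in $\zeta$, the function $\chi^k (1 - \chi)$ has coefficients of total absolute value $2^{-k} \binom{k}{\lfloor k/2 \rfloor} = O(k^{-1/2})$. This norm on polynomials is submultiplicative, $\chi$ has norm one, and $0 \leq m(\zeta^j) \leq 1$ for all $j$. So the left side of \eqref{eq:Decay} is $O(n^{-13/2})$. On the other hand, $K$ has dimension $10$, so the set where $1/n \leq 1 - \chi \leq 2/n$ has Haar measure of order $n^{-5}$. For large $n$, the right side of \eqref{eq:Decay} is therefore at least a positive multiple of $n^{-6}$. This is a contradiction.
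\end{proof}

\begin{remark}
Let $\mathcal M$ be obtained from $\Qw$ as in Theorem \ref{thm:Classification}. By Theorems \ref{thm:Embedding} and \ref{thm:Classification}, it contains every separable, stably finite C$^*$-algebra. Moreover, a separable $A$ is MF exactly when some faithful morphism $\Cu(A) \rightarrow \Cu(\Qw)$ has a lift $A \rightarrow \mathcal M$ which can be conjugated into $\Qw$. Our methods give no finite dimensional approximations, and they do not decide whether this happens for all stably finite, nuclear $A$.
\end{remark}

\end{document}
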